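\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\St}{\mathfrak{S}}
\newcommand{\dist}{\operatorname{dist}}

\title[Nonlocal obstacle problems with variable coefficients]{Regularity of solutions to nonlocal obstacle problems with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 47G20, 35B65}
\keywords{Obstacle problem, integro-differential operators, variable coefficients, free boundary}

\begin{document}

\begin{abstract}
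Obstacle problems for integro-differential operators of order $2s$ are well understood when the operator is translation invariant or has a local extension. Whether a similar theory holds for kernels depending on the point has been an open question.

We prove that it does, in divergence and in non-divergence form, for H\"older coefficients and obstacles of class $C^{1+s+\eps}$. Solutions are $C^{1+s}$, they have a unique blowup at every free boundary point, and the regular part of the free boundary is $C^{1,\alpha}$. In non-divergence form any H\"older exponent larger than $1-s$ is allowed, and this threshold is sharp.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the optimal regularity of the solutions, and the regularity of the free boundary, for the obstacle problem
\begin{equation}\label{e.op}
\min\{\cL u-f,\;u-\varphi\}=0\quad\text{in }\Omega,\qquad
\cL u(x)=\mathrm{p.v.}\int_{\R^n}\big(u(x)-u(x+y)\big)\,K(x,dy),
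\end{equation}
where $n\ge2$ and $K(x,\cdot)\ge0$ is a kernel of order $2s\in(0,2)$ which depends on $x$. We consider bounded viscosity solutions of two kinds:
\begin{itemize}
\item {\bf Global solutions}: $\Omega=\R^n$ and $u$ is uniformly continuous. We set $\|u\|_*=\|u\|_{L^\infty(\R^n)}$.
\item {\bf Local solutions}: $\Omega=B_2$ and $u$ is Lipschitz in $\R^n$. We set $\|u\|_*=\|u\|_{W^{1,\infty}(\R^n)}$.
\end{itemize}
Problem \eqref{e.op} describes the optimal stopping of a jump process whose jumps depend on its position. For $\cL=(-\Delta)^{1/2}$ it is the thin obstacle problem.

\medskip

For the fractional Laplacian, the $C^{1+s}$ regularity of solutions and the $C^{1,\alpha}$ regularity of the regular free boundary were proved by Caffarelli, Salsa and Silvestre \cite{CSS}, after \cite{Si}, by means of a local extension and a frequency formula. Where an extension exists, variable coefficients can be handled by local methods: see \cite{Gu,GS,RuS} for thin obstacles and \cite{PP} for drift terms. The theory for kernels without an extension was started by Caffarelli, Ros-Oton and Serra \cite{CRS}. The optimal regularity is due to Figalli, Ros-Oton and Serra \cite{FRS}, and Ros-Oton and Weidner extended it to classes of singular \cite{RW1} and of inhomogeneous \cite{RW2} kernels. Local estimates were obtained by Ros-Oton, Torres-Latorre and Weidner \cite{RTW}.

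The last five works concern translation invariant operators, and they differentiate the equation. Fern\'andez-Real and Ros-Oton ask in \cite[Open question 4.2]{FR} whether a similar theory can be developed for variable coefficients; the problem is also raised in \cite{RTW}. H\"older continuity is known even for measurable coefficients \cite{KKP}, but we know of no result on the optimal regularity or on the free boundary for general $x$-dependent kernels. A related gap concerns the obstacle. For general kernels the $C^{1+s}$ estimate is known for $\varphi\in C^{1+2s+\eps}$ \cite{RTW}. The natural condition $\varphi\in C^{1+s+\eps}$ is known to suffice for the fractional Laplacian \cite{CDS}, and is expected in \cite{RTW} to suffice in general.

\medskip

We settle both questions. Writing $y=r\theta$ with $\theta\in\Sp=\Sp^{n-1}$, we assume that
\[
K(x,dy)=\frac{dr}{r^{1+2s}}\,\mu_x(d\theta)+\frac{b(x,y)}{|y|^{n+2s}}\,dy\ \ge 0,
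\]
where, for some $0<\lambda\le\Lambda$ and all $x,z,y$:
\begin{itemize}
\item[(H1)] $\mu_x$ is an even nonnegative measure, $\mu_x(\Sp)\le\Lambda$, and $\int|\nu\cdot\theta|^{2s}d\mu_x\ge\lambda$ for all $\nu\in\Sp$;
\item[(H2)] there are $\gamma\in(1-s,1)$ and $0<\kappa<\min\{1,2s\}$ such that
\[
\Big|\int_\Sp\psi\,d(\mu_x-\mu_z)\Big|\le\Lambda|x-z|^\gamma\|\psi\|_{C^\kappa(\Sp)}\qquad\forall\,\psi\in C^\kappa(\Sp);
\]
\item[(H3)] there is $\bar\gamma\in(\max\{s,1-s\},1]$ such that $|b(x,y)|\le\Lambda\min\{1,|y|\}^{\bar\gamma}$ and $|b(x,y)-b(z,y)|\le\Lambda|x-z|^{\bar\gamma}$.
\end{itemize}

\begin{theorem}\label{t.1}
Assume {\rm(H1)--(H3)}, $f\in C^\gamma(\R^n)$ and $\varphi\in C^{2s+\gamma}(\R^n)$. Let $u$ be a global or a local solution to \eqref{e.op}, and set
\[
\Gamma=\de\{u>\varphi\}\cap B_1,\qquad M_0=\|u\|_*+\|f\|_{C^\gamma(\R^n)}+\|\varphi\|_{C^{2s+\gamma}(\R^n)}.
\]
There are $C,\alpha>0$, depending only on $n$, $s$ and the constants in {\rm(H1)--(H3)}, such that:
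\begin{itemize}
\item[(i)] $\|u\|_{C^{1+s}(B_1)}\le CM_0$;
\item[(ii)] for every $z\in\Gamma$ there are $a_z\in[0,CM_0]$ and $\nu_z\in\Sp$ with
\[
\big|u(x)-\varphi(x)-a_z\big((x-z)\cdot\nu_z\big)_+^{1+s}\big|\le CM_0|x-z|^{1+s+\alpha}\qquad\forall\,x\in B_1;
\]
\item[(iii)] the set $\{z\in\Gamma:a_z>0\}$ is open in $\Gamma$, and near each of its points $\Gamma$ is a $C^{1,\alpha}$ graph.
\end{itemize}
\end{theorem}

The hypotheses cover the following operators.
\begin{itemize}
\item {\bf Non-divergence form}: $K=A(x,\theta)|y|^{-n-2s}dy$, where $A$ lies between two positive constants, is even and measurable in $\theta$, and is uniformly $C^\gamma$ in $x$, with $\gamma>1-s$.
\item {\bf Divergence form}: $K=A(x,x+y,\theta)|y|^{-n-2s}dy$, where $A(x,z,\theta)=A(z,x,-\theta)$ lies between two positive constants and is uniformly $C^{\bar\gamma}$ in $(x,z)$, with $\bar\gamma>\max\{s,1-s\}$. Here $\mu_x=A(x,x,\theta)d\theta$.
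\item {\bf Stochastic equations}: for $s>1/3$, minus the generator of $dX=A(X_-)dZ$, where $Z$ is any nondegenerate symmetric $2s$-stable process, $A$ is Lipschitz, and $A,A^{-1}$ are bounded. Here $\gamma=\kappa$, and the measures $\mu_x$ may be mutually singular.
\end{itemize}
Statement (i) fails for every $\gamma<1-s$, and (ii) fails for $\gamma=1-s$, even when $f$ and $\varphi$ are constant (Section \ref{s.sharp}). Along the way we also prove existence and uniqueness for the global problem with a discount term (Theorem \ref{t.beta}).

\medskip

Our strategy resembles in outline the work of Di Fazio and Spadaro \cite{DS} on quasi-linear thin obstacle problems, where neither translation invariance nor a monotonicity formula is available. They freeze the coefficients by rescaling, and use Frehse's control of the tangential derivatives \cite{Fr} to see that the limits are one-dimensional. Then a barrier, taken from \cite{FS}, turns an approximate one-sided inequality into an exact one, and this gives the uniqueness of blowups. Here a barrier with a similar role is applied to difference quotients, as in \cite{CSS,CRS,RW1}, and the tangential derivatives are improved from one scale to the next. The analysis of the frozen problem owes much to \cite{CRS,FRS,RW1}. We give it in full, because we need it for rougher data and measures, and at points which are not known beforehand to be on the free boundary.

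Two further observations allow us to unfreeze the coefficients without differentiating them. First, multiplication by a cut-off function turns a local solution into a global one, however the contact set meets the region of the cut-off. (For a compactly contained contact set this is noted in \cite{RTW}.) Hence at each scale the solution is close to a global solution of a frozen problem with Lipschitz datum. Second, by a connectedness argument, a small constant can be added to this datum so that the frozen solution has an expansion at the very same point.

\medskip

We do not study the points with $a_z=0$, nor local solutions which are merely bounded. For rough kernels, some regularity of $u$ outside $\Omega$ is needed for Schauder estimates already in the linear case \cite{RS}.

\section{Preliminaries}

\subsection{Notation and notion of solution}
We write $|w|_t$ for the norm of $C^t(\R^n)$, with the convention that $|w|_0$ and $|w|_1$ are the $L^\infty$ and $W^{1,\infty}$ norms. We set $x=(x',x_n)$, $\delta_hw=w(\cdot+h)-w$ and $\delta^2_hw=\delta_hw+\delta_{-h}w$. Lowering $\gamma$, we assume that
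\[
1-s<\gamma<\min\{\bar\gamma,\ \bar\gamma+1-2s\}.
\]
We fix exponents, depending only on $s$, and a weight:
\[
\max\{1,2s\}<\beta_0<1+s<\beta_1<1+\sigma<\min\{2,1+2s\},\qquad\omega(x)=\max\{1,|x|\}^\sigma .
\]
Constants depend on $n$, $s$, the constants in (H1)--(H3), and their subscripts.

Let $\St$ be the class of the operators
\[
Lw(x)=-\frac12\int\delta_y^2w(x)\,N(dy),\qquad N(dy)=r^{-1-2s}dr\,\mu(d\theta),
\]
with $\mu$ as in (H1). It is invariant under rotations. Denoting by $L_z\in\St$ the operator with measure $\mu_z$, we split
\[
\cL=\cM+T,\qquad \cM w(x)=(L_xw)(x),\qquad Tw(x)=-\int\delta_yw(x)\frac{b(x,y)}{|y|^{n+2s}}dy .
\]
The estimates we need on these operators are in Lemma \ref{l.op}.

Suppose that a bounded continuous function $u$ can be touched at $x$, locally and from one side, by a $C^2$ function. Since $1+\bar\gamma>2s$, the principal value $\cL u(x)$ then exists in $[-\infty,\infty]$. We call $u$ a \emph{viscosity solution} to \eqref{e.op} if $u\ge\varphi$ in $\Omega$, $\cL u\ge f$ at the points of $\Omega$ where $u$ can be touched from below, and $\cL u\le f$ at the points of $\Omega\cap\{u>\varphi\}$ where it can be touched from above. By monotone convergence this is the usual notion.

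Inequalities involving $L\in\St$ and functions $|w|\le C\omega$ are meant in the sense of distributions, unless otherwise stated. The class $\St$ is compact under weak convergence of the measures. Moreover, $L_kw_k\to Lw$ in distributions if $L_k\to L$, $w_k\to w$ a.e.\ and $|w_k|\le C\omega$. By (H1), with $c_0=(\lambda/2\Lambda)^{1/2s}$,
\begin{equation}\label{e.mass}
\mu(\{\theta\cdot\nu\ge c_0\})\ge\lambda/4\qquad\forall\,\nu\in\Sp .
\end{equation}
For $R\ge1$ we fix a smooth $\psi_R\ge0$ which vanishes in $B_R$ and equals $\omega$ outside $B_{2R}$. Then $|L\psi_R|+|\cL\psi_R|\le C_R$ in $\R^n$.

\subsection{Reduction to global solutions}\label{s.red}
For $\chi\in C_c^\infty(\R^n)$ and $w$ bounded and Lipschitz, the commutator
\begin{equation}\label{e.comm}
[L,\chi]w:=L(\chi w)-\chi Lw=wL\chi-\int\delta_y\chi\,\delta_yw\,N(dy)
\end{equation}
is defined pointwise by the right-hand side. The same applies to $[\cM,\chi]w$.

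Let $u$ be a local solution, and take $0\le\chi\in C_c^\infty(B_2)$ with $\chi=1$ in $B_{3/2}$. Then $U=\chi u$ is a viscosity solution to
\[
\min\{\cM U-\tilde f,\;U-\chi\varphi\}=0\quad\text{in }\R^n,\qquad\tilde f=\chi(f-Tu)+[\cM,\chi]u .
\]
Indeed, where $\chi>0$ the functions $U$ and $u$ can be touched at the same points, and there $\cM U-\tilde f=\chi(\cL u-f)$. Where $\chi=0$ we have $\cM U=\tilde f$. By Lemma \ref{l.op}, $|\tilde f|_\gamma\le CM_0$. Since $\cM$ satisfies (H1)--(H3), it is enough to prove Theorem \ref{t.1} for global solutions.

\subsection{Ros-Oton and Serra's results}

\begin{theorem}[{\cite[Theorems 1.1, 2.1 and 4.1]{RS}}]\label{t.RS}
Let $L\in\St$ and $|w|\le\omega$ in $\R^n$.
\begin{itemize}
\item[(a)] If $|Lw|\le1$ in $B_1$, then $\|w\|_{C^s(B_{1/2})}\le C$.
\item[(b)] If $t\in(0,1)$ and $2s+t\notin\mathbb N$, then $|w|_{2s+t}\le C_t(|w|_t+|Lw|_t)$.
\item[(c)] If $Lw=0$ in $\R^n$, then $w$ is constant.
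\item[(d)] If $w$ is continuous, $w=0$ in $\{x_n\le0\}$ and $Lw=0$ in $\{x_n>0\}$, then $w=c\,(x_n)_+^s$.
\end{itemize}
\end{theorem}

Part (a) is stated in \cite{RS} for bounded $w$, and extends by truncation. On functions of $x_n$ alone, $L$ acts as a multiple of the one-dimensional fractional Laplacian. Therefore
\begin{equation}\label{e.1d}
L(x_n)_+^s=0\quad\text{and}\quad L(x_n)_+^{s/2}\ge c\,x_n^{-3s/2}\qquad\text{in }\{x_n>0\},\ \text{with }c>0.
\end{equation}
The resolvent $(L+k)^{-1}$ is the convolution with a nonnegative measure of mass $1/k$. By (b) and interpolation,
\begin{equation}\label{e.res}
|(L+1)^{-1}g|_\beta\le C|g|_{\beta-2s}\qquad\text{uniformly for }\beta\in[\beta_0,\beta_1].
\end{equation}

\section{$C^\beta$ Regularity}

This section and the next one deal with the model problem
\begin{equation}\label{e.model}
\min\{\cL u+u-g,\;u\}=0\qquad\text{in }\R^n .
\end{equation}
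We first reach every exponent below the optimal one.

\begin{theorem}\label{t.beta}
Let $\beta\in[\beta_0,1+s)$ and $g\in C^{\beta-2s}(\R^n)$. Then \eqref{e.model} has a unique bounded viscosity solution $u=\cS g$. It solves \eqref{e.model} pointwise, and $|u|_\beta\le C_\beta|g|_{\beta-2s}$.
\end{theorem}

We begin with frozen coefficients. We show that blowups are one-dimensional and grow like $|x|^{1+s}$, which gives the theorem in that case. The general case follows by localization.

\subsection{The frozen problem}
Given $L\in\St$, consider
\begin{equation}\label{e.frozen}
\min\{Lv+v-g,\;v\}=0\qquad\text{in }\R^n .
\end{equation}

\begin{lemma}\label{l.frozen}
Let $\beta\in[\beta_0,\beta_1]$ and $|g|_{\beta-2s}\le1$. There is $v\ge0$ such that the distribution $m=Lv+v-g$ is nonnegative and vanishes in $\{v>0\}$, and
\[
|v|_1\le C,\qquad\delta_h^2v\ge-C|h|^\beta\quad\forall\,h .
\]
If moreover $v(x)\le H|x-z|^\beta$ for all $x$ and all zeros $z$ of $v$, then $|v|_\beta\le C(1+H)$. The constants do not depend on $\beta$.
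\end{lemma}

\begin{proof}
Let $\phi=-(L+1)^{-1}g$, so that $|\phi|_\beta\le C$ by \eqref{e.res}. The map $w\mapsto k(L+1+k)^{-1}\max\{w,\phi\}$ is a contraction in the uniform norm. It preserves the bounds
\[
|w|_0\le|\phi|_0,\qquad|\nabla w|_0\le|\nabla\phi|_0,\qquad\delta^2_hw\ge-|\delta_h^2\phi|_0 .
\]
Its fixed point $w_k$ satisfies these bounds and $(L+1)w_k=k(\phi-w_k)_+$. A subsequence converges locally uniformly to some $w$. Dividing the equation by $k$ we get $w\ge\phi$. Moreover $(L+1)w\ge0$, with equality in $\{w>\phi\}$. We take $v=w-\phi$, so that $m=(L+1)w$.

For the last claim, note that if $v(x+h)=0$ or $v(x-h)=0$, then $\delta_h^2w(x)\le A:=C(1+H)|h|^\beta$. Hence $(L+1)\delta_h^2w=-2m\le0$ in the open set $\{\delta_h^2w>A\}$, and Lemma \ref{l.touch} gives $\delta^2_hw\le A$. Thus $|\delta_h^2v|\le C(1+H)|h|^\beta$ for all $h$. We conclude by the characterization of $C^\beta$ through second differences.
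\end{proof}

Since $L\delta_hv=\delta_hm+\delta_h(g-v)$, for every $h$ we have
\begin{equation}\label{e.diff}
L\delta_hv\ge-C|h|^{\beta-2s}\ \text{ in }\{v>0\},\qquad\text{and}\qquad L\delta_hv\ge-C|h|\ \text{ in }\{v>0\}\ \text{ if }|g|_1\le1 .
\end{equation}

\subsection{Barriers}
The first lemma turns an approximate sign condition into an exact one. We set
\[
Jw(z)=\int_{|y|\ge1}w_+(z+y)\,N(dy).
\]

\begin{lemma}\label{l.bar}
Let $L\in\St$, $R\ge1$, $\eps>0$, and let $D$ be open. Let $w$ be continuous, with $w/\omega$ bounded, and
\[
w\ge-\eps\omega\ \text{ in }\R^n,\qquad w\ge0\ \text{ in }B_{2R}\setminus D,\qquad Lw\ge-\eps\ \text{ and }\ Jw>C_R\eps\ \text{ in }B_{2R}\cap D,
\]
where $C_R$ is large enough. Then $w+\eps\psi_R\ge0$ in $\R^n$. In particular $w\ge0$ in $B_R$.
\end{lemma}

\begin{proof}
Otherwise $W=w+\eps\psi_R$ has a negative global minimum, at a point $z\in B_{2R}\cap D$. Then $W-W(z)\ge w_+$, and Lemma \ref{l.touch} gives $Jw(z)\le(1+|L\psi_R|_0)\eps$, a contradiction.
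\end{proof}

\begin{lemma}\label{l.decay}
Let $L\in\St$, $R\ge1$ and $|\ell|\le R$. Let $w$ be continuous, with $|w|\le\omega$ in $\R^n$, $w\le0$ in $B_{2R}\cap\{x_n\le\ell\}$ and $Lw\le1$ in $B_{2R}\cap\{w>0\}$. Then $w\le C_R(x_n-\ell)_+^{s/2}$ in $B_R$.
\end{lemma}

\begin{proof}
The function $W=A(x_n-\ell)_+^{s/2}+\psi_R-w$ can be negative only in $B_{2R}\cap\{w>0\}$. By \eqref{e.1d}, $LW\ge1$ in this set if $A=C_R$ is large. So $W\ge0$ by Lemma \ref{l.touch}.
\end{proof}

\subsection{Blowups are one-dimensional}
The next result is proved in \cite{CRS,RW1}, through boundary Harnack inequalities, when $\mu$ has a suitable density. As (H1) provides no density, we keep their blow-down step and then tilt a direction of monotonicity, as is done for the classical obstacle problem.

\begin{proposition}\label{p.class}
Let $L\in\St$, and let $u\ge0$ be convex, with $u(0)=0$, $u\not\equiv0$ and $\|\nabla u\|_{L^\infty(B_R)}=o(R^\sigma)$ as $R\to\infty$. If $L\delta_hu\ge0$ in $\{u>0\}$ for all $h$, then $u=a(x\cdot\nu-\ell)_+^{1+s}$ for some $a>0$, $\nu\in\Sp$ and $\ell\ge0$.
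\end{proposition}

\begin{proof}
{\bf Step 1: blow-down.} Let $\Sigma=\bigcap_{R>0}R^{-1}\{u=0\}$. It is a closed convex cone, and the sets in the intersection decrease with $R$. Let $q(R)=R^{-\sigma}\|\nabla u\|_{L^\infty(B_R)}$, and pick $R_k\ge k$ with $2q(R_k)\ge\sup_{R\ge k}q(R)$. The functions $u_k(x)=u(R_kx)/(R_k^{1+\sigma}q(R_k))$ satisfy $|\nabla u_k|\le2\omega$ and, by convexity, $\sup_{B_2}u_k\ge1$. A subsequence converges to a convex function $v\ge0$ with
\[
v\not\equiv0,\qquad|\nabla v|\le2\omega,\qquad v=0\ \text{ in }\Sigma,\qquad L\delta_hv\ge0\ \text{ in }D:=\R^n\setminus\Sigma\quad\forall\,h.
\]
In particular $L\nabla v=0$ in $D$, and $\nabla v$ is continuous there by Theorem \ref{t.RS}(a). By convexity, $\de_ev\ge0$ for all $e\in-\Sigma$.

\smallskip
{\bf Step 2: $\Sigma$ has interior points.} Consider the distribution
\[
Z=-\frac12\int_{|y|\le1}\delta_y^2v\,N(dy)+\int_{|y|>1}\big(v+v(y)-v(\cdot+y)\big)N(dy).
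\]
The first term is nonpositive and the second is a continuous function. Since $\delta_hZ=L\delta_hv\ge0$ in $D$ for all $h$, $Z$ is locally constant in $D$, and each of its values there is a lower bound for $Z$ in $\R^n$. So $Z$ is a locally bounded function, constant in $D$. If $\Sigma$ had no interior it would be a null set, and then $L\delta_hv=0$ in $\R^n$. By Theorem \ref{t.RS}(c), $v$ would be affine, hence zero.

\smallskip
{\bf Step 3: for $e\in-\Sigma$, either $\de_ev\equiv0$ or $\de_ev>0$ in $D$.} Fix $e_0$ in the interior of $-\Sigma$. The set $D$ is connected, because the rays $x+te_0$, $t\ge0$, with $x\in D$ stay in $D$ and enter a fixed half-space contained in $D$.

Let $B\Subset D$ be a ball, and let $\zeta\in C_c(D;[0,1])$ equal $1$ in $B$. Then $w=\zeta\de_ev\ge0$ is continuous, and $Lw=-L((1-\zeta)\de_ev)\ge0$ in $B$. If $w(z)=0$ with $z\in B$, Lemma \ref{l.touch} shows that $w$ vanishes on the lines $z+\R\theta$, $\theta\in\operatorname{supp}\mu$. These directions span $\R^n$, so repeating the argument $n$ times we find that $w=0$ near $z$. Thus $\{\de_ev=0\}$ is open and closed in $D$, which proves the claim.

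Every line parallel to $e_0$ meets $\Sigma$, so $\de_{e_0}v\not\equiv0$. Hence $\de_{e_0}v>0$ in $D$, and $\{v=0\}=\Sigma$.

\smallskip
{\bf Step 4: $\Sigma$ is a half-space.} Let $e\in\de(-\Sigma)$, and suppose that $\de_ev>0$ in $D$. Then $\de_ev\ge2d>0$ on the compact set $G=\overline{B_5}\cap\{\dist(\cdot,\Sigma)\ge c_0/2\}$. If $|e'-e|\le\eps$ and $\eps$ is small, then $\de_{e'}v\ge d$ in $G$ and $\de_{e'}v\ge-2\eps\omega$ a.e. For small $t>0$, the function $w=\delta_{te'}v/t$ thus satisfies $w\ge-4\eps\omega$ in $\R^n$, $w\ge0$ in $\Sigma$ and $Lw\ge0$ in $D$.

Given $z\in B_2\cap D$, let $\nu$ be the unit vector pointing to $z$ from its projection onto $\Sigma$. By convexity, $\dist(z+r\theta,\Sigma)\ge r\,\theta\cdot\nu$. Hence $w(z+r\theta)\ge d$ whenever $r\in[1,2]$ and $\theta\cdot\nu\ge c_0$, and \eqref{e.mass} gives $Jw(z)\ge cd$.

For small $\eps$, Lemma \ref{l.bar} yields $w\ge0$ in $B_1$. In particular $v(-te')\le v(0)=0$. So $e'\in-\Sigma$ for all $e'$ near $e$, which is absurd.

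Therefore $\de\Sigma$ is contained in the proper subspace $\{e:\de_ev\equiv0\}$. Since $\de\Sigma$ separates the interior of $\Sigma$ from $D$, this subspace is a hyperplane and $\Sigma$ is a half-space, say $\{x_n\le0\}$.

\smallskip
{\bf Step 5.} Being convex and zero on $\Sigma$, $u$ is a nondecreasing function of $x_n$, and $\{u=0\}=\{x_n\le\ell\}$ with $\ell\ge0$. In $\{x_n>\ell\}$ the derivative $\de_nu$ is continuous and $L\de_nu=0$. Lemma \ref{l.decay}, applied to a fixed multiple of $-\delta_{-te_n}u/t$, shows that $\de_nu$ is continuous across $\{x_n=\ell\}$. We conclude by Theorem \ref{t.RS}(d).
\end{proof}

\subsection{Growth at contact points}
Let $\beta$ and $v$ be as in Lemma \ref{l.frozen}, with $v(0)=0$, and set
\[
q(r)=r^{1-\beta}\|\nabla v\|_{L^\infty(B_r)}\le Cr^{1-\beta}.
\]
Suppose that $\sup q>M$, with $M$ large. Choose $\rho$ with $q(\rho)>M$ and $2\rho>\sup\{r:q(r)>M\}$. Then $\rho\le1$, and $q(r)\le2q(2r)\le2M$ for all $r\ge\rho$. We call
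\begin{equation}\label{e.resc}
\tilde v(x)=\frac{v(\rho x)}{q(\rho)\rho^\beta}
\end{equation}
an \emph{$M$-rescaling}. By Lemma \ref{l.frozen} and \eqref{e.diff},
\begin{gather}
\|\nabla\tilde v\|_{L^\infty(B_1)}=1,\qquad\|\nabla\tilde v\|_{L^\infty(B_R)}\le2R^{\beta-1}\quad\forall\,R\ge1,\label{e.growth}\\
\delta_h^2\tilde v\ge-\frac CM|h|^\beta,\qquad L\delta_h\tilde v\ge-\frac CM|h|^{\beta-2s}\quad\text{in }\{\tilde v>0\}.\label{e.small}
\end{gather}

\begin{lemma}\label{l.comp}
Fix $\beta$. Let $v_k$ be $M_k$-rescalings, for possibly different operators and data, with $M_k\to\infty$. Then $\beta\ge1+s$. Up to a subsequence and a rotation, $v_k\to P$ in $W^{1,\infty}_{\rm loc}(\R^n)$, where
\[
\nabla P=(1-\ell)^{-s}(x_n-\ell)_+^s\,e_n\qquad\text{for some }\ell\in[0,1).
\]
\end{lemma}

\begin{proof}
A subsequence converges locally uniformly to a function $P$, which is convex by \eqref{e.small}. Summing the first inequality of \eqref{e.small} over the increments $2^{-j}h$, at each point of differentiability we get
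\[
\nabla v_k(x)\cdot h\le v_k(x+h)-v_k(x)+CM_k^{-1}|h|^\beta .
\]
Together with \eqref{e.growth} this gives $\sup_{B_2}P\ge1$. So Proposition \ref{p.class} applies to $P$, and \eqref{e.growth} forces $\beta\ge1+s$. As $P\in C^1$, the same inequality with $|h|$ small shows that $\nabla v_k\to\nabla P$ in $L^\infty_{\rm loc}$. Thus $\|\nabla P\|_{L^\infty(B_1)}=1$, which gives the stated form.
\end{proof}

\begin{proposition}\label{p.frozen}
Theorem \ref{t.beta} holds for $\cL=L\in\St$, and the solution is the one constructed in Lemma \ref{l.frozen}.
\end{proposition}

\begin{proof}
Let $|g|_{\beta-2s}\le1$. Since $\beta<1+s$, Lemma \ref{l.comp} shows that for some $M=C_\beta$ there are no $M$-rescalings. Hence $v(x)\le M|x-z|^\beta$ for every zero $z$ of $v$, and Lemma \ref{l.frozen} gives $|v|_\beta\le C_\beta$. In particular $m$ is continuous and \eqref{e.frozen} holds pointwise. Uniqueness follows from Lemma \ref{l.cp}.
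\end{proof}

\subsection{Freezing the coefficients}

\begin{lemma}\label{l.apriori}
Let $\beta\in[\beta_0,1+s)$, and let $u\in C^\beta(\R^n)$ solve \eqref{e.model} pointwise. Then $|u|_\beta\le C_\beta|g|_{\beta-2s}$. If moreover $u(x)\le H|x-z|^\beta$ for all $x$ and all zeros $z$ of $u$, then
\begin{equation}\label{e.unif}
|u|_\beta\le C(|g|_{\beta-2s}+H),\qquad\text{with $C$ independent of }\beta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\chi_0\in C_c^\infty(B_1;[0,1])$ with $\chi_0=1$ in $B_{1/2}$. For $z\in\R^n$ and $\delta\in(0,1)$ set
\[
\chi=\chi_0\Big(\frac{\cdot-z}\delta\Big),\qquad U=\chi u,\qquad G=\chi(g-Tu)+[L_z,\chi]u+\chi(L_z-\cM)u .
\]
Then $L_zU+U-G=\chi(\cL u+u-g)$, so $U$ is the solution to \eqref{e.frozen} with operator $L_z$ and datum $G$. By Lemma \ref{l.op},
\[
|G|_{\beta-2s}\le C_\delta(|g|_{\beta-2s}+|u|_1)+\eta(\delta)|u|_\beta,\qquad\eta(0^+)=0 .
\]
Proposition \ref{p.frozen} gives $|U|_\beta\le C_\beta|G|_{\beta-2s}$. Moreover $|u|_\beta\le\sup_z|U|_\beta+C_\delta|u|_1$. We choose $\delta$ small and absorb the term with $\eta(\delta)$. We then use $|u|_1\le\eps|u|_\beta+C_\eps|u|_0$ and $|u|_0\le|g|_0$ (Lemma \ref{l.cp}). This proves the first bound.

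For the second, note that $\chi\ge0$ vanishes quadratically at its zeros. So $U(x)\le(H+C_\delta|u|_0)|x-z'|^\beta$ for every zero $z'$ of $U$. Lemma \ref{l.frozen} then gives $|U|_\beta\le C(|G|_{\beta-2s}+H+C_\delta|u|_0)$. We conclude as before, now with $\delta$ independent of $\beta$.
\end{proof}

\subsection*{Proof of Theorem \ref{t.beta}}
By Lemmas \ref{l.apriori} and \ref{l.cp}, we only have to find a pointwise solution in $C^\beta$. The operators $\cL^t=(1-t)L_0+t\cL$, $t\in[0,1]$, have nonnegative kernels and satisfy (H1)--(H3). For $t=0$ the problem is solvable by Proposition \ref{p.frozen}.

Suppose that it is solvable for $\cL^t$ and all data, with solution operator $\cS_t$. Consider
\[
w\mapsto\cS_t\big(g+(\cL^t-\cL^{t'})w\big)\qquad\text{on }X=\{|w|_\beta\le2C_\beta|g|_{\beta-2s}\}.
\]
Since $|(\cL^t-\cL^{t'})w|_{\beta-2s}\le C|t-t'||w|_\beta$, this map sends $X$ into itself when $|t-t'|\le c_\beta$. The set $X$ is convex, and compact for locally uniform convergence. The map is continuous in this topology, by Lemma \ref{l.op}(i) and uniqueness. The Schauder--Tychonoff theorem gives a fixed point, which solves the problem for $\cL^{t'}$. We reach $t=1$ in finitely many steps.\qed

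\section{$C^{1+s}$ Regularity and the free boundary}

Let $\cP=\{a(x\cdot\nu)_+^{1+s}:a\ge0,\ \nu\in\Sp\}$. This family is closed for the norm $\|P\|=\sup_{B_1}|P|$. The goal of this section is the following result, from which Theorem \ref{t.1} is deduced in Section \ref{s.end}.

\begin{theorem}\label{t.opt}
Let $|g|_\gamma\le1$, $u=\cS g$ and $\Gamma=\de\{u>0\}$. Then $|u|_{1+s}\le C$. For each $z\in\Gamma$ there is $P_z\in\cP$ with $\|P_z\|\le C$ and
\[
|u(z+x)-P_z(x)|\le C|x|^{1+s+\alpha}\qquad\forall\,x\in\R^n.
\]
The set $\{z\in\Gamma:P_z\ne0\}$ is open in $\Gamma$, and near each of its points $\Gamma$ is a $C^{1,\alpha}$ graph.
\end{theorem}

\subsection{Directions of monotonicity}

\begin{lemma}\label{l.mono}
For every $R\ge1$ there is $\eps_R>0$ with the following property. Let $L\in\St$, $e\in\R^n$ and $0<\eps\le\eps_R$. Let $0\le v\in C^1(\R^n)$, with $\nabla v/\omega$ bounded, satisfy
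\[
\de_ev\ge(x_n-1)_+^s-\eps\omega\ \text{ in }\R^n,\qquad L\delta_{te}v\ge-\eps t\ \text{ in }\{v>0\}\quad\forall\,t>0 .
\]
Then $\de_ev\ge0$ in $B_R$. If in addition $v\in C^{\beta_0}_{\rm loc}$, $v(0)=0$, and $L\delta_{te}v(0)\ge-\eps t$ for all $t>0$, then $v(te)>0$ for all small $t>0$.
\end{lemma}

\begin{proof}
For $t|e|\le1$, the function $w=\delta_{te}v/t$ satisfies $w\ge(x_n-2)_+^s-2\eps\omega$, and $w\ge0$ in $\{v=0\}$. Let $z\in B_{2R}$, $\theta_n\ge c_0$ and $c_0r\in[2R+3,4R+6]$. Then $w(z+r\theta)\ge1/2$ if $\eps_R$ is small. So $Jw\ge c_R>0$ in $B_{2R}$ by \eqref{e.mass}, and Lemma \ref{l.bar} gives $W=w+2\eps\psi_R\ge0$. Letting $t\to0$ proves the first claim.

If $v(te)=v(0)=0$, then $W(0)=0$ and $-C_R\eps\le LW(0)\le-Jw(0)\le-c_R$. This is false for small $\eps_R$.
\end{proof}

\subsection{Uniqueness of blowups for the frozen problem}
Let $p=1+4/s$. We say that a function $0\le v\in C^1(\R^n)$ is \emph{$\eps$-flat} if $0\in\de\{v>0\}$ and, for some $L\in\St$,
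\[
|\de_nv-(x_n)_+^s|\le\eps\omega,\qquad|\nabla'v|\le\eps^p\omega,\qquad L\delta_hv\ge-\eps^{2p}|h|\ \text{ in }\{v>0\}\quad\forall\,h .
\]
The tangential derivatives are required to be much smaller than the error in the normal one. This confines the free boundary to a strip which is negligible at order $\eps$.

\begin{lemma}\label{l.flat}
There are $\eps_0,\rho_0\in(0,1)$ with the following property. If $v$ is $\eps$-flat and $\eps\le\eps_0$, then $v(\rho_0Ox)/(a\rho_0^{1+s})$ is $\eps/2$-flat for some $a>0$ and some rotation $O$ with $|a-1|\le\eps$ and $|O-I|\le C\eps^p$.
\end{lemma}

\begin{proof}
The number $\rho_0$ is fixed in Step 3 and depends only on the structural constants. It suffices to show that every sequence of $\eps$-flat functions with $\eps\to0$ has a subsequence along which the conclusion eventually holds. We omit the index, and set
\[
W=\big(\eps^{-p}\nabla'v,\ \eps^{-1}(\de_nv-(x_n)_+^s)\big),\qquad\text{so that }|W^i|\le\omega .
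\]

{\bf Step 1.} Fix $R\ge1$ and let $\ell=4R\eps^{p-1}$. For $e=(e',1)$ with $|e'|\le\eps^{1-p}$ we have $\de_ev\ge(x_n)_+^s-2\eps\omega$ and $\eps^{2p}|e|\le2\eps$. By Lemma \ref{l.mono}, $\de_ev\ge0$ in $B_{4R}$ when $\eps$ is small. Since $0\in\de\{v>0\}$, it follows that
\[
v=0\ \text{ in }B_{4R}\cap\{x_n\le-\ell\},\qquad v>0\ \text{ in }B_{4R}\cap\{x_n>\ell\}.
\]

{\bf Step 2.} For a unit vector $e$, the function $-\delta_{te}v/t$ is nonpositive in $\{v=0\}$ and satisfies $L(-\delta_{te}v/t)\le\eps^{2p}$ in $\{v>0\}$. We apply Lemma \ref{l.decay} to it, after dividing by $2\eps^p$ if $e\perp e_n$ and by $4$ if $e=\pm e_n$. This gives
\[
\eps^{-p}|\nabla'v|+|\de_nv|\le C_R(x_n+\ell)_+^{s/2}\qquad\text{in }B_{2R}.
\]
As $\ell^{s/2}=C_R\eps^2$, we get $|W^i|\le C_R\eps$ in $B_{2R}\cap\{x_n\le\ell\}$. By \eqref{e.1d}, $|LW^i|\le\eps$ in $B_{2R}\cap\{x_n>\ell\}$. Lemma \ref{l.decay}, applied to $(\pm W^i-C_R\eps)/2$, now yields
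\[
|W^i|\le C_R\big(\eps+(x_n)_+^{s/2}\big)\qquad\text{in }B_R.
\]
By this bound and Theorem \ref{t.RS}(a), a subsequence of $W$ converges locally uniformly in $\R^n$. The limit vanishes in $\{x_n\le0\}$ and solves the limit homogeneous equation in $\{x_n>0\}$. By Theorem \ref{t.RS}(d) it equals $(c',c_n)(x_n)_+^s$, with $|c_i|\le1$.

\smallskip
{\bf Step 3.} Let $a=1+\eps c_n$, let $\nu$ be the unit vector in the direction $(\eps^pc',1)$, and let $\Pi$ be the projection onto $\nu^\perp$. Then
\begin{align*}
|\Pi\nabla v|&\le|\nabla'v-\eps^pc'\de_nv|\le\eps^p\big(|W'-c'(x_n)_+^s|+C\eps\omega\big),\\
|\de_\nu v-a(x\cdot\nu)_+^s|&\le\eps|W^n-c_n(x_n)_+^s|+C\eps^{ps}\omega .
\end{align*}
Since $ps>2$, the quantity $\eps^{-p}|\Pi\nabla v|+\eps^{-1}|\de_\nu v-a(x\cdot\nu)_+^s|$ is $o(1)$ in $B_1$ and at most $C\omega$ in $\R^n$.

Choose $O$ with $Oe_n=\nu$ and $|O-I|\le C\eps^p$. The function $\hat v(x)=v(\rho_0Ox)/(a\rho_0^{1+s})$ satisfies
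\[
\eps^{-p}|\nabla'\hat v|+\eps^{-1}|\de_n\hat v-(x_n)_+^s|\le\big(o(1)\rho_0^{-s}+C\rho_0^{\sigma-s}\big)\omega .
\]
For the rotated operator $\hat L$ we also have $\hat L\delta_h\hat v\ge-2\rho_0^s\eps^{2p}|h|$ in $\{\hat v>0\}$. It is enough to fix $\rho_0$ with $C\rho_0^{\sigma-s}\le2^{-p-1}$ and $2\rho_0^s\le4^{-p}$.
\end{proof}

\begin{proposition}\label{p.exp}
Let $v$ solve \eqref{e.frozen} with $|g|_1\le1$, and let $m=Lv+v-g$. If $v(0)=m(0)=0$, there is $P\in\cP$ such that $|v-P|\le C|x|^{1+s+\alpha_0}$ in $B_1$. Here $\alpha_0\in(0,1)$ is a structural constant.
\end{proposition}

\begin{proof}
We take $\beta=\beta_1$. Dividing by a constant, we may assume that also $|g|_{\beta_1-2s}\le1$. By Proposition \ref{p.frozen}, $v\in C^{\beta_0}$. Since $m(0)=0$, the second inequality in \eqref{e.diff} also holds pointwise at the origin. An $M$-rescaling therefore satisfies $L\delta_h\tilde v\ge-C|h|/M$ in $\{\tilde v>0\}\cup\{0\}$.

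We claim that, if $M$ is a large structural constant, $\tilde v$ is $\eps_0$-flat after a rotation. Let $v_k$ be such rescalings with $M_k\to\infty$, and let $P$ and $\ell$ be given by Lemma \ref{l.comp}. Since $\beta_1-1<\sigma$, \eqref{e.growth} gives $|\nabla v_k-\nabla P|\le o(1)\,\omega$ in $\R^n$. For large $k$, both parts of Lemma \ref{l.mono} apply with $R=1$ and all $e=(e',1)$, $|e'|\le1$. Thus $v_k>0$ in $D=B_1\cap\{|x'|<x_n\}$, and in particular $0\in\de\{v_k>0\}$.

It follows that $L\de_nP=0$ in $D$ for a limit operator $L$. If $\ell>0$, then $\de_nP\ge0$ vanishes near $\ell e_n/2\in D$, and $L\de_nP<0$ there by \eqref{e.mass}. So $\ell=0$, and the claim follows.

Fix this $M$. If $\sup q\le M$, then $v\le M|x|^{\beta_1}$ and we take $P=0$. Otherwise we iterate Lemma \ref{l.flat} on $\tilde v$. We obtain $a_j$ and $\nu_j$ with $|a_{j+1}-a_j|\le C2^{-j}$, $|\nu_{j+1}-\nu_j|\le C2^{-jp}$ and
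\[
|\nabla\tilde v-a_j(x\cdot\nu_j)_+^s\nu_j|\le C2^{-j}\rho_0^{js}\qquad\text{in }B_{\rho_0^j}.
\]
Let $\rho_0^{\alpha_1}=1/2$. Then there is $\tilde P\in\cP$ with $\|\tilde P\|\le C$ and $|\tilde v-\tilde P|\le C|x|^{1+s+\alpha_1}$ in $B_1$. Outside $B_1$ we have $|\tilde v-\tilde P|\le C|x|^{\beta_1}$ by \eqref{e.growth}. We scale back through \eqref{e.resc}, where $q(\rho)\le2M$ and $\rho\le1$. The result follows with $\alpha_0=\min\{\alpha_1,\beta_1-1-s\}$.
\end{proof}

\subsection{Uniqueness of blowups for variable coefficients}
The next proposition is the central step. We compare $u$ with a frozen solution at a scale $r$, and use the comparison at a slightly smaller scale.

\begin{proposition}\label{p.core}
In the setting of Theorem \ref{t.opt}, for each $z\in\Gamma$ there is $P_z\in\cP$ with $\|P_z\|\le C$ and $|u(z+x)-P_z(x)|\le C|x|^{1+s+\alpha_2}$ in $\R^n$. Here $\alpha_2\in(0,1)$ is a structural constant.
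\end{proposition}

\begin{proof}
We assume $z=0$, and set
\[
L=L_0,\qquad\tau=\frac{\gamma+s-1}6,\qquad\alpha_2=\frac{\tau\alpha_0}2,\qquad\beta=\max\{\beta_0,1+s-\alpha_2\}.
\]
By Theorem \ref{t.beta}, $|u|_\beta\le C$. The function $m=\cL u+u-g\ge0$ is continuous and vanishes on the closure of $\{u>0\}$. By Lemma \ref{l.op},
\begin{equation}\label{e.F}
Lu=m+F,\qquad F=g-u-Tu+(L-\cM)u,\qquad|F(x)-F(0)|\le C|x|^\gamma .
\end{equation}

{\bf Step 1: cutting off at scale $r$.} For $r\in(0,1]$ let $u_r(x)=r^{-\beta}u(rx)$. Then $u_r(0)=0$, $\nabla u_r(0)=0$ and $[\nabla u_r]_{C^{\beta-1}(\R^n)}\le C$. Fix cut-off functions $\chi\in C_c^\infty(B_2;[0,1])$ and $\zeta\in C_c^\infty(B_4;[0,1])$, equal to $1$ in $B_1$ and in $B_3$ respectively. In $B_2$ we have $L(\zeta u_r)=m_r+F_r+\Phi$, where
\[
m_r=r^{2s-\beta}m(r\,\cdot),\qquad F_r=r^{2s-\beta}\big(F(r\,\cdot)-F(0)\big),\qquad\Phi=r^{2s-\beta}F(0)-L\big((1-\zeta)u_r\big).
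\]
The gradient of $(1-\zeta)u_r$ vanishes in $B_3$ and is bounded by $C\omega$, so $|\nabla\Phi|\le C$ in $B_2$. Since $m_r(0)=F_r(0)=0$, we also have $|\Phi(0)|=|L(\zeta u_r)(0)|\le C$. Set
\[
U=\chi u_r,\qquad G=\chi\Phi+[L,\chi](\zeta u_r)+U .
\]
Then $|G|_1\le C$ by Lemma \ref{l.op}(iii), and $LU+U-(G+\chi F_r)=\chi m_r$. Thus $U$ solves \eqref{e.frozen} with datum $G+\chi F_r$, where
\[
|\chi F_r|_0\le E:=Cr^{2s+\gamma-\beta}\le C.
\]

{\bf Step 2: choice of the frozen solution.} For $|c|\le E$, let $V_c$ solve \eqref{e.frozen} with datum $G+c$, and put $\bar m_c=LV_c+V_c-G-c$. By Lemma \ref{l.cp},
\[
V_{-E}\le U\le V_E,\qquad|V_c-U|_0\le2E,\qquad|V_c-V_{c'}|_0\le|c-c'|.
\]
The functions $V_c$ are bounded in $C^{\beta_0}$, so $V_c(0)$ and $\bar m_c(0)$ are continuous in $c$. The closed sets $\{c:V_c(0)=0\}$ and $\{c:\bar m_c(0)=0\}$ cover $[-E,E]$. The first contains $-E$. The second contains $E$, because $0$ lies in the closure of $\{U>0\}\subset\{V_E>0\}$.

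By connectedness the two sets have a common point $c$. Proposition \ref{p.exp}, applied to a multiple of $V_c$, gives $P\in\cP$ with
\[
|u_r-P|\le2E+C|x|^{1+s+\alpha_0}\qquad\text{in }B_1 .
\]

{\bf Step 3: choice of the scale.} Given $\rho\in(0,1]$, take $r=\rho^{1-\tau}\ge\rho$. Scaling back, we find $P^\rho\in\cP$ with
\[
\sup_{B_\rho}|u-P^\rho|\le Cr^{2s+\gamma}+Cr^{\beta-1-s}\rho^{1+s+\tau\alpha_0}\le C\rho^{1+s+\alpha_2}.
\]
Here we used $(1-\tau)(2s+\gamma)\ge1+s+3\tau$ and $r^{\beta-1-s}\le\rho^{-\alpha_2}$. By homogeneity, $\|P^1\|\le C$ and $\|P^\rho-P^{\rho/2}\|\le C\rho^{\alpha_2}$. Hence $P^{2^{-j}}$ converges to some $P_0\in\cP$, which satisfies the estimate in $B_1$. Outside $B_1$ the estimate follows from $|u|_0\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{t.opt}}
The expansion is Proposition \ref{p.core}, and it remains true with the smaller exponent $\alpha=\alpha_2/2$.

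\smallskip
\emph{Optimal regularity.} If $u(z)=0<u(x)$, the segment from $z$ to $x$ meets $\Gamma$. The expansion then gives $u(x)\le C\min\{1,|x-z|^{1+s}\}$. So \eqref{e.unif} yields $|u|_\beta\le C$ for all $\beta\in[\beta_0,1+s)$, with $C$ independent of $\beta$. We let $\beta\uparrow1+s$.

\smallskip
\emph{Free boundary.} Write $P_z=a_z(x\cdot\nu_z)_+^{1+s}$. Let $z,z'\in\Gamma$ with $d=|z-z'|\le1$. Comparing the two expansions in $B_\rho(z)$, with $\rho=d^{1/(1+\alpha_2)}$, we get
\[
\|P_z-P_{z'}\|\le C(\rho^{\alpha_2}+d/\rho)\le Cd^{\alpha}.
\]
Hence $a_z=\|P_z\|$ and $a_z\nu_z=c\int_{B_1}xP_z\,dx$ are $C^\alpha$ on $\Gamma$. In particular $\{a_z>0\}$ is open.

Fix $z_0$ with $a_{z_0}>0$. From now on constants may depend on $a_{z_0}$, and $z,z'\in\Gamma$ are close to $z_0$. Then $|\nu_z-\nu_{z'}|\le Cd^\alpha$. Since $u(z')=0$, the expansion at $z$ gives $(z'-z)\cdot\nu_z\le Cd^{1+\alpha}$. Exchanging $z$ and $z'$, we obtain
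\[
|(z'-z)\cdot\nu_z|\le Cd^{1+\alpha}.
\]
By Whitney's extension theorem there is a $C^{1,\alpha}$ function with value $0$ and gradient $\nu_z$ at all these points. So, in a small cylinder $Q$ around $z_0$, $\Gamma$ is contained in a $C^{1,\alpha}$ graph. This graph splits $Q$ into two connected open sets $Q^\pm$, with $\nu_{z_0}$ pointing into $Q^+$. In each of them $u$ is either positive or identically zero, and $u>0$ in $Q^+$ by the expansion.

Suppose that $u>0$ in $Q^-$ as well. Then $m=0$ in $Q$, by continuity. The functions $w_\rho=\rho^{-1-s}u(z_0+\rho\,\cdot)$ converge to $P_{z_0}$ as $\rho\to0$, and $|\nabla w_\rho|\le C|x|^s$. By \eqref{e.F}, centred at $z_0$, we have $L_{z_0}\delta_hw_\rho=O(\rho^{\gamma+s-1})$ on compact sets. Thus $L_{z_0}\delta_hP_{z_0}=0$ in $\R^n$ for all $h$, which contradicts Theorem \ref{t.RS}(c). So $u=0$ in $Q^-$, and $\Gamma\cap Q$ is the whole graph.\qed

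\subsection{Proof of Theorem \ref{t.1}}\label{s.end}
By Section \ref{s.red} we may assume that $u$ is a global solution. Let $\beta=\beta_0$. For $g\in C^{\beta-2s}$, the function $w=\cS_\varphi g:=\varphi+\cS(g-\cL\varphi-\varphi)$ solves
\[
\min\{\cL w+w-g,\;w-\varphi\}=0\quad\text{in }\R^n,\qquad\text{with }|w|_\beta\le C(|g|_{\beta-2s}+M_0).
\]
The function $u$ is a viscosity solution to this problem with the continuous datum $f+u$.

Given $\eps>0$, let $u_0$ be a mollification of $u$ with $|u-u_0|_0\le\eps$, and set $u_{j+1}=\cS_\varphi(f+u_j)$. By Lemma \ref{l.cp}, $|u-u_j|_0\le\eps$ for all $j$. By interpolation,
\[
|u_{j+1}|_\beta\le C(M_0+|u_j|_{\beta-2s})\le C(M_0+\eps)+\tfrac12|u_j|_\beta .
\]
So $|u_j|_\beta\le C(M_0+\eps)$ for large $j$. Letting $\eps\to0$ we get $|u|_\beta\le CM_0$.

Now $g=f+u-\cL\varphi-\varphi$ satisfies $|g|_\gamma\le CM_0$ by Lemma \ref{l.op}(i), and $u-\varphi=\cS g$ by Lemma \ref{l.cp}. Theorem \ref{t.opt} gives the conclusion.\qed

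\subsection{On the threshold $\gamma>1-s$}\label{s.sharp}
Let $E$ be a closed orthant with vertex at the origin, and let $d$ be a regularized distance to $E$. For $\beta\in(\max\{1,2s\},1+s]$ put $u=\chi d^\beta$, where $\chi\ge0$ is a cut-off function equal to $1$ near the origin. Then $u\in C^\beta(\R^n)$, and $(-\Delta)^su\in C^{\beta-2s}$ is negative at $0$. In a small ball, $A=-1/(-\Delta)^su$ is positive and of class $C^{\beta-2s}$, and
\[
\min\{A(x)(-\Delta)^su+1,\;u\}=0 .
\]
After rescaling and extending $A$, $u$ is a local solution with $f=-1$, $\varphi=0$ and coefficients in $C^{\beta-2s}$. For $\beta<1+s$ it is not $C^{1+s}$. For $\beta=1+s$ the coefficients are $C^{1-s}$ and $u$ is comparable to $\dist(\cdot,E)^{1+s}$ near $0$. Hence (ii) fails at the origin, where the free boundary has a corner.

\appendix

\section{Estimates on the operators}

\begin{lemma}\label{l.op}
Let $\beta\in[\beta_0,1+s]$ and $\chi\in C_c^\infty(\R^n)$. The following bounds hold uniformly in $\beta$. They apply in particular when $\cL=\cM\in\St$.
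\begin{itemize}
\item[(i)] $|\cL w|_{\beta-2s}\le C|w|_\beta$, and this also holds for $\beta=2s+\gamma$. If $w_j\to w$ locally uniformly with $|w_j|_\beta$ bounded, then $\cL w_j\to\cL w$ locally uniformly.
\item[(ii)] $|Tw|_\gamma\le C|w|_1$ and $|[\cM,\chi]w|_\gamma\le C_\chi|w|_1$.
\item[(iii)] $|[L,\chi]w|_1\le C_\chi|w|_\beta$ for $L\in\St$.
\item[(iv)] $|(L_z-\cM)w(x)|\le C|x-z|^\gamma|w|_\beta$. For $\chi=\chi_0((\cdot-z)/\delta)$ as in Lemma \ref{l.apriori}, $|\chi(L_z-\cM)w|_{\beta-2s}\le\eta(\delta)|w|_\beta$, where $\eta(0^+)=0$.
\end{itemize}
The constant $C_\chi$ is invariant under translations of $\chi$.
\end{lemma}

\begin{proof}
Let $D_\theta w=-\frac12\int_0^\infty\delta_{r\theta}^2w\;r^{-1-2s}dr$, so that $L_zw=\int D_\theta w\,d\mu_z$. We claim that, if $|w|_\beta\le1$,
\begin{equation}\label{e.D}
\|D_\cdot w(x)\|_{C^\kappa(\Sp)}\le C,\qquad\|D_\cdot\delta_hw(x)\|_{C^{\beta-1}(\Sp)}\le C|h|^{\beta-2s}.
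\end{equation}
Indeed, the functions $\theta\mapsto\delta^2_{r\theta}w(x)$ and $\theta\mapsto\delta^2_{r\theta}\delta_hw(x)$ have $C^1$ norm at most $Cr^\beta$. We use this for $r<1$ and for $r<|h|$, respectively. For $r>1$, the first has $C^\kappa$ norm at most $Cr^\kappa$. For $r>|h|$, the second has $C^{\beta-1}$ norm at most $C|h|r^{\beta-1}$, because $[\delta_hw]_{C^{\beta-1}}\le|h|$. Integration in $r$ gives \eqref{e.D}, since $\kappa<2s$ and $\beta-1<2s<\beta$. The argument also works for $\beta=2s+\gamma$. With (H2), \eqref{e.D} gives the bound in (i) for $\cM$, and the first bound in (iv).

Next let $|w|_1\le1$ and $k(x,y)=\delta_yw(x)\,b(x,y)$. Then $|k|\le C\min\{1,|y|\}^{1+\bar\gamma}$ and, for $|h|\le1$,
\begin{align*}
|k(x+h,y)-k(x,y)|&\le C\min\{|h|,|y|\}\min\{1,|y|\}^{\bar\gamma}+C\min\{1,|y|\}\min\{|h|,|y|\}^{\bar\gamma}\\
&\le C|h|^\gamma\min\{1,|y|\}^{1+\bar\gamma-\gamma}.
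\end{align*}
Since $1+\bar\gamma-\gamma>2s$, we get $|Tw|_\gamma\le C$. This completes the bound in (i). The convergence in (i) follows from dominated convergence and equicontinuity.

The same inequalities hold for $k(x,y)=\delta_yw(x)\delta_y\chi(x)$. Moreover, $\theta\mapsto k(x,r\theta)$ then has $C^\kappa$ norm at most $C_\chi\min\{r^2,r^\kappa\}$. So (H2) controls the change of the measure in \eqref{e.comm}, and (ii) follows. For (iii) we differentiate \eqref{e.comm} and use $|\nabla_xk|\le C_\chi|w|_\beta\min\{1,|y|\}^\beta$.

Finally, let $|w|_\beta\le1$ and $Y=(L_z-\cM)w$. For $x,\bar x\in B_\delta(z)$,
\[
Y(x)-Y(\bar x)=\int\big(D_\theta w(x)-D_\theta w(\bar x)\big)\,d(\mu_z-\mu_x)+\int D_\theta w(\bar x)\,d(\mu_{\bar x}-\mu_x).
\]
Each function in the unit ball of $C^{\beta_0-1}(\Sp)$ is uniformly $\eps$-close to one with $C^\kappa$ norm at most $C_\eps$. By \eqref{e.D}, the first integral is thus at most $C(\eps+C_\eps\delta^\gamma)|x-\bar x|^{\beta-2s}$ in absolute value, for every $\eps>0$. The second is at most $C\delta^{\gamma+s-1}|x-\bar x|^{\beta-2s}$. Also $[\chi]_{C^{\beta-2s}}\sup_{B_\delta(z)}|Y|\le C\delta^{\gamma+s-1}$. This proves (iv).
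\end{proof}

\section{Maximum principles}

\begin{lemma}\label{l.touch}
Let $L\in\St$, and let $w$ be continuous with $w/\omega$ bounded.
\begin{itemize}
\item[(i)] If $w$ has a global minimum at $z$, and $Lw\ge f$ near $z$ with $f$ continuous, then $\int(w(z+y)-w(z))\,N(dy)\le-f(z)$.
\item[(ii)] If $w$ is bounded, $A\ge0$ and $Lw+w\le0$ in $\{w>A\}$, then $w\le A$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $w_t$ be the mollifications of $w$, and let $\xi=1-e^{-|x-z|^2}$. For small $t$, the function $W=w_t+\eps\xi$ has a global minimum at a point $z_t$, and $z_t\to z$. There
\[
\int(W(z_t+y)-W(z_t))\,N(dy)=-LW(z_t)\le-f(z)+o(1)+C\eps .
\]
We let $t\to0$, using Fatou's lemma, and then $\eps\to0$.

(ii) Suppose that $\sup w>A$. Let $z_\eps$ be a minimum point of $\eps\psi_1-w$, so that $w(z_\eps)\to\sup w$. Part (i) gives $w(z_\eps)\le C\eps$, a contradiction.
\end{proof}

\begin{lemma}\label{l.cp}
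Let $g_1,g_2$ be bounded. Let $u$ be a bounded viscosity solution to $\min\{\cL u+u-g_1,u-\varphi\}=0$ in $\R^n$, and let $v\in C^{\beta_0}(\R^n)$ be a pointwise solution to the same problem with datum $g_2$. Then
\[
-\sup(g_2-g_1)_+\le u-v\le\sup(g_1-g_2)_+ .
\]
\end{lemma}

\begin{proof}
The mollifications $v_\eps$ converge to $v$ in $C^{\beta}$ for every $\beta<\beta_0$, so $\cL v_\eps\to\cL v$ uniformly. Suppose that $A=\sup(u-v)>0$. Let $x_\eps$ be a maximum point of $u-v_\eps-\eps\psi_1$. Then $(u-v)(x_\eps)\to A$, so $u(x_\eps)>\varphi(x_\eps)$ for small $\eps$. Since $K\ge0$, at $x_\eps$ we have
\[
g_1-u\ge\cL u\ge\cL v_\eps+\eps\cL\psi_1\ge g_2-v-o(1).
\]
Hence $A\le\sup(g_1-g_2)$. The other bound follows in the same way, at a maximum point of $v_\eps-u-\eps\psi_1$.
\end{proof}

\end{document}
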